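\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Intro}[1]{{\small #1}\par\medskip}
\newcommand{\overview}{\par\medskip\noindent{\sc Overview: }}
\newcommand{\remark}{\par\medskip\noindent{\sc Remark. }}

\begin{document}
\title{Escaping Points of Exponential Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rottenfu{\ss}er and Schleicher showed that the escaping points of a cosine
map are connected to $\infty$ by dynamic rays. We extend this to sums
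$\sum a_je^{\lambda_jz}$ with arbitrary complex frequencies, which in general
have unbounded sets of critical values. For every choice of frequencies and
almost all coefficients, every escaping point is joined to $\infty$ by a
uniformly escaping curve. For an explicit class of frequencies, including
those of $\cos z+\cosh z$, this holds for all coefficients. The result does
not extend to all exponential polynomials: the escaping set of
$z+1+e^z+e^{(1/2-1000i)(z-i)}$ has a component consisting of one point. This
is a counterexample to Eremenko's conjecture in closed form.
\end{abstract}

\tableofcontents

\section{Introduction}

For a polynomial, the points which tend to $\infty$ under iteration are swept
out by dynamic rays, and much of the combinatorial theory of Julia sets rests
on these curves. For a transcendental entire function $f$, the
\emph{escaping set} $I(f)=\{z\colon f^{\circ n}(z)\to\infty\}$ comes with no
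such structure. Eremenko \cite{E} suggested that all components of $I(f)$ are
unbounded (\emph{Eremenko's conjecture}), and even that every escaping point
can be joined to $\infty$ by a curve in $I(f)$ (its \emph{strong form}).

The strong form was proved for exponential maps by Schleicher and Zimmer
\cite{SZ}, and for the cosine maps $ae^z+be^{-z}$ by Rottenfu{\ss}er and
Schleicher \cite{RS}. Rottenfu{\ss}er, R\"uckert, Rempe and Schleicher
\cite{RRRS} extended it to finite compositions of functions of finite order
whose singular values form a bounded set; see also Bara\'nski \cite{Ba} and
the survey \cite{BR}.

Here we consider the \emph{exponential sums}
\begin{equation}\label{EqSum}
f(z)=\sum_{j=1}^N a_je^{\lambda_jz},
\end{equation}
with coefficients $a_j\in\C^*$ and distinct frequencies $\lambda_j\in\C$, not
all zero. Cosine maps have the frequencies $\pm1$. Unless the frequencies lie
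on a line through $0$, almost every such sum has unbounded critical values,
so \cite{RRRS} does not apply. The closest earlier work concerns the case
that the frequencies are the $N$-th roots of unity, $N\ge3$. Sixsmith
\cite{Si} showed that $I(f)$ is then a spider's web, in particular connected.
Dourekas \cite{D} found a Cantor bouquet of hairs in the Julia set when all
$a_j=1$. These results do not provide a curve through a given escaping point.

Our main result, Theorem~\ref{ThmMain}, does provide one. \emph{For any
frequencies and Lebesgue almost all coefficients, every escaping point of
\eqref{EqSum} eventually maps onto the tail of a dynamic ray, and it is
joined to $\infty$ by a uniformly escaping curve.} Under an explicit
condition on the frequencies, no coefficients have to be excluded. This
covers the cosine family and Sixsmith's families with $N\geq4$. For a
completely arbitrary sum, the conclusion holds for every escaping point,
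except possibly for points with $\ln|f^{\circ n}(z)|=O(N^n)$. We have not
been able to decide whether exceptions really occur.

One would like to have such a theorem for all exponential polynomials, where
the $a_j$ may be polynomials. This is impossible, even for the weak form of
the conjecture. We prove in Theorem~\ref{ThmPoint} that \emph{the escaping
set of}
\begin{equation}\label{EqExample}
f(z)=z+1+e^z+e^{(1/2-1000i)(z-i)}
\end{equation}
\emph{has a connected component which is a single point.} The strong form was
first disproved in \cite{RRRS} (see also \cite{Br}), and the conjecture
itself by Mart\'{\i}-Pete, Rempe and Waterman \cite{MRW}. Those functions are
produced by approximation or by quasiconformal methods. As far as we know,
\eqref{EqExample} is the first counterexample to either form which is an
elementary function. It has order one.

Section~\ref{SecEstimates} contains two basic estimates. In
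Section~\ref{SecRadial} we find a class of curves which is preserved under
pull-back, even through critical points. In Section~\ref{SecTails} we obtain
ray tails as limits of such curves, and we isolate the only obstruction to
convergence. Section~\ref{SecAll} removes this obstruction under the
hypotheses above. Sections~\ref{SecChannels} and~\ref{SecPoint} treat the map
\eqref{EqExample} and can be read independently. Section~\ref{SecEpilogue}
says what remains open.

\medskip
{\sc Notation.} We write $z_n=f^{\circ n}(z)$, and likewise $y_n$ and $w_n$
for the orbits of $y$ and $w$. The open disk with center $z$ and radius $r$
is $D(z,r)$. Let $M(r)=\max_{|z|=r}|f(z)|$. A point $z$ is \emph{fast
escaping} if, for a fixed large $r$, there is an $n_0$ with
$|z_{n_0+n}|\ge M^{\circ n}(r)$ for all $n$.

In Sections~\ref{SecEstimates}--\ref{SecAll}, $f$ is a sum \eqref{EqSum}, and
constants may depend on $f$. We set
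\[
L=\max_j|\lambda_j|,\qquad h(z)=\max_j\Re(\lambda_jz).
\]
The function $h$ is $L$-Lipschitz and $\ln|f|\le h+O(1)$. Hence $h\to+\infty$
along every escaping orbit. The points where the maximum defining $h$ is
attained more than once form finitely many half-lines starting at $0$, the
\emph{transition half-lines}.

\section{Dominant Terms and Expansion}\label{SecEstimates}

\Intro{Where $f$ is large, it resembles a single exponential except in
finitely many half-strips. Even there, it expands connected sets which are
not too small.}

\begin{lemma}[Dominant Terms]\label{LemDominant}
There are $W,h_0>0$ and $c_0\in(0,L]$ with the following property. Let $S$ be
the closed $W$-neighborhood of the union of those transition half-lines along
which $h\to+\infty$. Suppose that $h(z)\ge h_0$. If $z\in S$, then
$h(z)\ge c_0|z|$. If $z\notin S$, then $h(z)=\Re(\lambda_jz)$ for a unique
$j$, and
\[
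\left|\frac{f(z)}{a_je^{\lambda_jz}}-1\right|\le\frac12,\qquad
\left|\frac{f'(z)}{\lambda_ja_je^{\lambda_jz}}-1\right|\le\frac12 .
\]
The constants are uniform for coefficients in a compact subset of $(\C^*)^N$.
\end{lemma}

\begin{proof}
The case $N=1$ is trivial. If $z$ has distance $\delta>0$ from the transition
half-lines, then one index $j$ realizes the maximum throughout $D(z,\delta)$.
Therefore
\begin{equation}\label{EqGap}
\Re(\lambda_kz)\le h(z)-|\lambda_j-\lambda_k|\,\delta\qquad(k\ne j).
\end{equation}
For large $W$, this gives both estimates whenever $\delta>W$ and $h(z)>0$.
Within distance $W$ of a half-line on which $h\le0$ we have $h\le LW$, so we
take $h_0>LW$. Finally, $S$ is a finite union of half-strips, on each of
which $h(z)=p|z|+O(1)$ for some $p>0$.
\end{proof}

In particular, every critical point $c$ with $h(c)\ge h_0$ lies in $S$.

\begin{lemma}[Expansion of Connected Sets]\label{LemExpansion}
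There is a $c_1>0$ such that
\[
\diam f(Y)\ge c_1e^{h(z)}\min\{1,\diam Y\}^N
\]
whenever $Y$ is connected, $z\in Y$ and $h(z)>0$. Moreover, the number of
critical points in a disk of radius $1$, counted with multiplicity, is
uniformly bounded.
\end{lemma}

\begin{proof}
Write
\[
g(\zeta)=e^{-h(z)}\bigl(f(z+\zeta)-f(z)\bigr)
=\sum_{\lambda_j\ne0}b_j(e^{\lambda_j\zeta}-1).
\]
Since $h(z)>0$, the number $\max|b_j|$ lies between $\min|a_j|$ and
$\max|a_j|$. By the Vandermonde determinant, the largest coefficient of the
Taylor polynomial $T$ of $g$ of degree $N$ is bounded away from $0$.

Let $r=r_0\min\{1,\diam Y\}>0$, where $r_0\le1/3$. The connected set $Y-z$
contains points $\zeta_0,\dots,\zeta_N$ with $|\zeta_k|=kr/N$. The points
$\zeta_k/r$ are $1/N$-separated, so Lagrange interpolation of $T(r\zeta)$
gives $\max_k|T(\zeta_k)|\ge c_2r^N$ with a constant $c_2>0$. As
$g(\zeta_k)-T(\zeta_k)=O(r^{N+1})$, the first claim follows when $r_0$ is a
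small constant.

The sums $\zeta\mapsto f'(z+\zeta)$, scaled so that their largest coefficient
has modulus $1$, lie in a compact family of non-zero entire functions. The
second claim now follows from Hurwitz's theorem.
\end{proof}

It follows that for large $|w|$, the components of $f^{-1}(D(w,1))$ are
bounded, so $f$ is proper on each of them. Hence a curve which stays outside
a sufficiently large disk can be lifted under $f$, starting at any preimage
of its initial point. At critical points the lift is not unique, and we allow
any choice.

\section{Radial Curves}\label{SecRadial}

\Intro{We show that a curve which neither turns back far nor winds much keeps
these properties when it is pulled back. They are versions, for single
curves, of the bounded wiggling and bounded slope conditions imposed on
tracts in \cite{RRRS}.}

\begin{definition}[Radial Curve]
A curve $\gamma$ in $\C^*$ is \emph{$K$-radial} if for all $s\le t$
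\[
|\gamma(t)|\ge e^{-K}|\gamma(s)|\qquad\text{and}\qquad
|\arg\gamma(t)-\arg\gamma(s)|\le K,
\]
where $\arg\gamma$ is a continuous branch of the argument.
\end{definition}

\begin{proposition}[Pull-Back of Radial Curves]\label{PropPullback}
There are $K,R,D\ge2$ with the following property. If $f\circ\gamma$ is
$K$-radial and $|f\circ\gamma|\ge R$, then $\gamma$ is $K$-radial, and for
all $s\le t$
\begin{equation}\label{EqDiam}
\diam\gamma[s,t]\le D\bigl(1+\rho(s,t)\bigr),\qquad\text{where }
\rho(s,t)=\ln^+\left|\frac{f(\gamma(t))}{f(\gamma(s))}\right|.
\end{equation}
\end{proposition}

\begin{proof}
Put $K=\max\{4\pi,\ln(2L/c_0)\}$. The implied constants below do not depend
on $R$ or $\gamma$. By taking $R$ large, we can make $h\circ\gamma$ and
$|\gamma|$ as large as we wish. Note that $\rho(s',t')\le\rho(s,t)+2K$ if
$[s',t']\subset[s,t]$.

\emph{Step 1: the function $h$.} Let $Y=\gamma[s,t]$. We claim that
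\begin{equation}\label{EqH}
h(\gamma(t))\ge\max_Yh-O(1),\qquad \max_Yh-\min_Yh\le\rho(s,t)+O(1).
\end{equation}
This is clear if $\diam Y\le1$. Otherwise Lemma~\ref{LemExpansion} gives
\[
\max_Yh\le\ln\max_Y|f|+O(1)\le\ln|f(\gamma(t))|+O(1)\le h(\gamma(t))+O(1).
\]
Since also $\min_Yh\ge\ln|f(\gamma(s))|-O(1)$, both inequalities follow.

\emph{Step 2: arcs outside $S$.} Suppose that $\gamma$ avoids $S$ on the open
interval $(s,t)$. The dominant index $j$ is constant there, and a continuous
branch of $\ln f\circ\gamma$ equals $\lambda_j\gamma+\ln a_j+O(1)$. As
$f\circ\gamma$ is $K$-radial,
\begin{equation}\label{EqStraight}
\lambda_j\bigl(\gamma(t)-\gamma(s)\bigr)=\rho(s,t)+O(1).
\end{equation}
Now $\Re(\lambda_j\gamma(s))>0$ and $\rho(s,t)\ge0$, so
$|\gamma(t)|\ge|\gamma(s)|-O(1)$.

\emph{Step 3: the modulus.} If $\gamma[s,t]$ meets $S$, let $s'\in[s,t]$ be
minimal with $\gamma(s')\in S$. By Steps 1 and 2,
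\[
L|\gamma(t)|\ge h(\gamma(t))\ge h(\gamma(s'))-O(1)\ge c_0|\gamma(s)|-O(1).
\]
So in all cases $|\gamma(t)|\ge(c_0/2L)|\gamma(s)|$ when $R$ is large.

\emph{Step 4: the argument.} Choose $j$ with $|\lambda_j|=L$. Then
$\Re(\lambda_k\overline{\lambda_j})<L^2$ for $k\ne j$. Hence there is a
$\theta\in(0,1)$ such that the sector $|\arg(\lambda_jz)|\le\theta$ meets $S$
in a bounded set and has dominant index $j$. If $\arg\gamma$ varied by more
than $4\pi$, then a subarc would cross this sector from one side to the
other. Along this subarc, $\Im(\lambda_jz)$ would change by at least
$2L\sin\theta\cdot\inf|\gamma|$. For large $R$ this contradicts
\eqref{EqStraight}. So $\gamma$ is $K$-radial.

\emph{Step 5: the diameter.} Let $\rho=\rho(s,t)$. If $Y$ avoids $S$, then
\eqref{EqDiam} follows from \eqref{EqStraight}. Otherwise \eqref{EqStraight}
shows that each point of $Y$ is within distance $O(1+\rho)$ of $Y\cap S$. On
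each half-strip of $S$ we have $h(z)=p|z|+O(1)$, so by \eqref{EqH} its
intersection with $Y$ has diameter $O(1+\rho)$. Thus the connected set $Y$ is
covered by boundedly many disks of radius $O(1+\rho)$.
\end{proof}

Fix these constants. We call a curve $\gamma$ \emph{$m$-admissible} if
$f^{\circ n}\circ\gamma$ is $K$-radial and has modulus at least $R$ for
$0\le n\le m$. Set $F(x)=e^{x/(2D)}$, and choose $D_1\ge2D(K+1)$ such that
$F(x)\ge2x$ for $x\ge D_1$. The next lemma plays the role of
\cite[Lemma~5.1]{RS} and \cite[Lemma~3.1]{RRRS}.

\begin{lemma}[Separation Along Admissible Curves]\label{LemSeparation}
Let $\gamma$ be $m$-admissible and suppose that
$\diam f^{\circ n}(\gamma[s,t])\ge D_1$. Then for $1\le k\le m-n$,
\[
|f^{\circ(n+k)}(\gamma(t))|\ge F^{\circ k}(D_1)\,|f^{\circ(n+k)}(\gamma(s))|.
\]
\end{lemma}

\begin{proof}
Let $d_n=\diam f^{\circ n}(\gamma[s,t])$. By \eqref{EqDiam}, the quotient of
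the two moduli at time $n+1$ is at least $e^{d_n/D-1}\ge F(d_n)$. Hence
$d_{n+1}\ge(F(d_n)-1)R\ge F(d_n)$, and we continue by induction.
\end{proof}

\section{Construction of Ray Tails}\label{SecTails}

\Intro{As in \cite{SZ,RS}, we pull back straight half-lines. Because of the
critical points we have no uniform contraction, and we use compactness
instead.}

\begin{definition}[Ray Tails and Unexpanded Continua]
A \emph{ray tail} is a curve $\gamma\colon[0,\infty)\to\C$ such that every
$f^{\circ n}\circ\gamma$, $n\ge0$, is injective and tends to $\infty$, and
such that $f^{\circ n}\to\infty$ uniformly on $\gamma$.

An \emph{unexpanded continuum} is a compact connected set $Y\subset I(f)$,
containing more than one point, for which
$\sup_n\diam f^{\circ n}(Y)<\infty$.
\end{definition}

\begin{lemma}[Unexpanded Continua Escape Slowly]\label{LemSlow}
Let $Y$ be an unexpanded continuum and $y\in Y$. Then, as $n\to\infty$,
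\[
\diam f^{\circ n}(Y)=O\bigl(e^{-h(y_n)/N}\bigr)\qquad\text{and}\qquad
\ln|y_n|=O(N^n).
\]
\end{lemma}

\begin{proof}
Let $d_n=\diam f^{\circ n}(Y)>0$. The first estimate follows from
Lemma~\ref{LemExpansion}, because $d_{n+1}$ is bounded and
$h(y_n)\to\infty$. The same lemma gives $d_{n+1}\ge d_n^N$ for large $n$, so
$\ln(1/d_n)=O(N^n)$. Hence $h(y_n)=O(N^n)$, and the second estimate follows.
\end{proof}

\begin{theorem}[Ray Tail or Unexpanded Continuum]\label{ThmTails}
Let $f$ be any exponential sum, and let $z\in I(f)$ lie on no unexpanded
continuum. Then for all large $n$, the point $z_n$ is the initial point of a
ray tail whose other points are fast escaping.
\end{theorem}

\begin{proof}
No $z_n$ lies on an unexpanded continuum. Otherwise we could take a small
subcontinuum containing $z_n$, and its local preimage under $f^{\circ n}$
would be an unexpanded continuum containing $z$. It therefore suffices to
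construct a tail starting at $z$ under the assumption that $|z_n|\ge e^KR$
for all $n\ge0$.

Pull the half-line $t\mapsto(1+t)z_m$ back along the orbit to a curve
$\gamma_m$ from $z$ to $\infty$. By Proposition~\ref{PropPullback} and
downward induction on $n$, the curve starting at $z_n$ is $K$-radial and so
has modulus at least $e^{-K}|z_n|\ge R$. Thus $\gamma_m$ exists and is
$m$-admissible.

\medskip
\emph{Claim. For all $\eps,r>0$ there is a $k$ with the following property.
Let $\gamma$ be $k$-admissible with $\gamma(0)=z$, and suppose that
$|\gamma|\le r$ on $[0,t]$ and $\diam\gamma[s,t]\ge\eps$. Then
$\diam f^{\circ n}(\gamma[s,t])\ge D_1$ for some $n\le k$.}

\medskip
Suppose that there are counterexamples $(\alpha_k,s_k,t_k)$ for all $k$.
Along a subsequence, $\alpha_k[s_k,t_k]\to Y$ and $\alpha_k[0,t_k]\to Y'$ in
the Hausdorff metric, and $\alpha_k(t_k)\to y\in Y$. Both limits are continua
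of diameter at least $\eps$ on which $|f^{\circ n}|\ge e^{-K}|z_n|$ for all
$n$. The continuum $Y$ is unexpanded. The continuum $Y'$ is not, since it
contains $z$. So $\diam f^{\circ n}(Y')>D_1$ for some $n$. We apply
Lemma~\ref{LemSeparation} to $\alpha_k[0,t_k]$ and let $k\to\infty$. This
gives $|y_{n+j}|\ge F^{\circ j}(D_1)$ for all $j\ge1$, contradicting
Lemma~\ref{LemSlow}. The claim is proved.

Fix $\eps>0$ and $r>|z|$, take $k$ from the claim, and let $m>k$. Consider
non-overlapping subarcs of $\gamma_m$, of diameter at least $\eps$, which
occur before $\gamma_m$ first reaches modulus $r$. Suppose that $q$ of them
have the same $n$ in the claim. By Lemma~\ref{LemSeparation},
$|f^{\circ(n+1)}|$ gains a factor of at least $e^{K+1}$ along each of these.
Between consecutive ones it loses a factor of at most $e^K$. Hence
$e^q\le M^{\circ(n+1)}(r)$. So the number of subarcs is bounded independently
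of $m$. The rest of $\gamma_m$ has modulus at least $e^{-K}r$.

Regard the $\gamma_m$ as curves in the Riemann sphere which end at $\infty$.
We have shown that for every $j\ge1$ there is a $q_j$ such that each
$\gamma_m$ can be cut into at most $q_j$ arcs of spherical diameter at most
$1/j$. (Finitely many values of $m$ are absorbed by increasing $q_j$.) This
is a classical compactness condition; compare \cite{AB}. Indeed, for each $j$
choose a non-atomic probability measure of full support on the parameter
interval of $\gamma_m$ which gives each of these arcs mass at least $1/q_j$.
Add these measures with weights $2^{-j}$, and use the distribution function
as a new parameter. An interval shorter than $2^{-j}/q_j$ now meets at most
two of the arcs, so the curves are equicontinuous.

Let $\gamma$ be a uniform limit of a subsequence, stopped when it first
reaches $\infty$. It is $m$-admissible for all $m$, so
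$|f^{\circ n}\circ\gamma|\ge e^{-K}|z_n|\to\infty$. By \eqref{EqDiam} and
induction, each $f^{\circ n}\circ\gamma$ tends to $\infty$. Parametrize
$\gamma$ by $[0,\infty)$ so that it is constant on no interval. For $s<t$,
the claim and Lemma~\ref{LemSeparation} yield an $n$ with
\[
|f^{\circ(n+j)}(\gamma(t))|\ge F^{\circ j}(D_1)\,|f^{\circ(n+j)}(\gamma(s))|
\qquad(j\ge1).
\]
Thus no iterate identifies $\gamma(s)$ and $\gamma(t)$. Moreover, $\gamma(t)$
is fast escaping, because $F(x^2)\ge M(x)^2$ for large $x$.
\end{proof}

\section{Rays for All Escaping Points}\label{SecAll}

\Intro{An unexpanded continuum has to pass close to many critical points. We
show that this is impossible for almost all coefficients, and for all
coefficients if the critical values are sparse enough.}

The first lemma is a quantitative form of the familiar principle that
pull-backs of bounded degree shrink; compare \cite{CJY}.

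\begin{lemma}[Many Critical Points]\label{LemDegree}
Suppose that $f$ has an unexpanded continuum, and let $0<r\le1/2$ and
$h_1>0$. Then there are $y\in I(f)$ and $c_3>0$ such that the following holds
for all large $n$. Let $B_n=D(y_n,r)$, and for $j<n$ let $B_j$ be the
component of $f^{-1}(B_{j+1})$ containing $y_j$. Then $h\ge h_1$ on all
$B_j$, we have $\diam B_j<r$ for $j<n$, and
\[
2^{\nu_n}\ge c_3h(y_n),
\]
where $\nu_n$ is the sum over $j<n$ of the numbers of critical points in
$B_j$, counted with multiplicity.
\end{lemma}

\begin{proof}
Let $Y$ be unexpanded and $y\in Y$. After replacing both by forward images,
we may assume that $h(y_j)$ is as large as we wish for all $j\ge0$. The first
two assertions then follow from Lemma~\ref{LemExpansion} by downward
induction.

The $B_j$ are simply connected by the maximum principle. By the
Riemann--Hurwitz formula, $f^{\circ n}\colon B_0\to B_n$ is proper of degree
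$d\le2^{\nu_n}$. Let $P$ be the monic polynomial of degree $d$ whose roots
are the preimages of $y_n$ in $B_0$. Then $P/(f^{\circ n}-y_n)$ is
holomorphic in $B_0$. Its boundary values have modulus at most $1/r$, since
$\diam B_0<1$. Hence $|f^{\circ n}-y_n|\ge r|P|$ on $B_0$.

For large $n$, Lemma~\ref{LemSlow} gives $f^{\circ n}(Y)\subset B_n$, so
$Y\subset B_0$. A continuum $Y$ has logarithmic capacity at least
$\diam Y/4$, and $\max_Y|P|$ is at least the $d$-th power of the capacity
\cite[Chapter~5]{Ra}. Therefore
\[
r\,(\diam Y/4)^d\le\diam f^{\circ n}(Y)=O\bigl(e^{-h(y_n)/N}\bigr),
\]
which gives $d\ge c_3h(y_n)$.
\end{proof}

We say that $f$ has \emph{separated critical orbits} if there is an $h_1$
such that no orbit segment $c,f(c),\dots,f^{\circ m}(c)$ with $m\ge1$, which
starts at a critical point and lies in $\{h\ge h_1\}$, ends within distance
$1$ of a critical point.

\begin{lemma}[Separated Critical Orbits]\label{LemSeparated}
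A sum with separated critical orbits has no unexpanded continuum.
\end{lemma}

\begin{proof}
In Lemma~\ref{LemDegree}, at most one of the sets $B_j$ could contain
critical points. Then $\nu_n$ would be bounded by Lemma~\ref{LemExpansion},
whereas $h(y_n)\to\infty$.
\end{proof}

\begin{proposition}[Almost All Coefficients]\label{PropAE}
For any frequencies, $f$ has separated critical orbits for Lebesgue almost
every $(a_1,\dots,a_N)\in\C^N$.
\end{proposition}

\begin{proof}
\emph{Step 1: the critical values are large.} Let the coefficients range over
a compact subset of $(\C^*)^N$, so that $S$ is fixed. For $z\in S$ there are
$j\ne k$ with $\Re(\lambda_jz),\Re(\lambda_kz)\ge h(z)-2LW$. With the other
coefficients fixed, the affine map
\[
(a_j,a_k)\mapsto e^{-h(z)}\bigl(f(z),f'(z)\bigr)
\]
has determinant bounded away from $0$. So the coefficients for which
$|f(z)|+|f'(z)|\le\delta e^{h(z)}$ have measure $O(\delta^4)$.

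Cover $S\cap\{m\le|z|\le m+1\}$ by $O(m^2)$ disks of radius $1/m$ with
centers in $S$. Suppose that one of them contains a critical point $c$ with
$|f(c)|\le e^{h(c)}/|c|$. Since $f'$ and $f''$ are $O(e^h)$, we then have
$|f|+|f'|=O(e^h/m)$ at its center. So such a critical point exists only for a
set of coefficients of measure $O(m^{-2})$. By the Borel--Cantelli lemma, for
almost all coefficients
\begin{equation}\label{EqCritical}
|f(c)|\ge e^{h(c)}/|c|\quad\text{for all but finitely many critical points
$c\in S$.}
\end{equation}
The sum of $|f(c)|^{-1/2}$ over these critical points converges, by
Lemmas~\ref{LemDominant} and~\ref{LemExpansion}.

\emph{Step 2: one critical orbit.} Fix a sum $g$ which satisfies
\eqref{EqCritical}, and let $f_t=e^tg$ for $|t|<2$. The set $S$ and the
critical points do not depend on $t$. We use a parameter version of
McMullen's area estimate \cite{McM}.

Let $\mathcal L$ be the union of the lines $\Re((\lambda_j-\lambda_k)z)=0$,
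$j\ne k$, and $\Re(\lambda_jz)=0$, $\lambda_j\ne0$. Put
\[
E=\{z\colon\dist(z,\mathcal L)\le|z|^{1/2}\},\qquad
G=\{z\notin E\colon h(z)>0\}.
\]
Let $z\in G$ be large, with dominant index $j$. Then
$h(z)\ge|\lambda_j||z|^{1/2}$. For $\zeta=z+O(1)$, it follows from
\eqref{EqGap} that
\begin{equation}\label{EqGood}
|f_t(\zeta)|\ge|z|^2,\qquad
g'(\zeta)/g(\zeta)=\lambda_j\bigl(1+O(1/|z|)\bigr).
\end{equation}

Let $c$ be a critical point for which $v=g(c)$ is large, and write
$\xi_k(t)=f_t^{\circ k}(c)$. For $n\geq1$, let $P_n$ be the set of
$t\in D(0,1)$ with $\xi_1(t),\dots,\xi_{n-1}(t)\in G$ and $\xi_n(t)\in E$.
We will show that $\bigcup_nP_n$ has area $O(|v|^{-1/2})$.

Take $t_0\in P_n$ and put $v_k=\xi_k(t_0)$. Then
$|v_k|\ge(|v|/e)^{2^{k-1}}$ for $1\le k\le n$. Define $A_1=1$ and
$A_{k+1}=\lambda_jv_kA_k$, where $j$ is the dominant index at $v_k$. We claim
that for $k\le n$, the function $\xi_k$ has no zeros on
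$\Delta_k=D(t_0,1/|A_k|)$ and satisfies there
\[
\left|\frac{\xi_k'}{A_k\xi_k}-1\right|\le C\sum_{m<k}\frac1{|v_m|}\le\frac12,
\]
with $C$ depending only on $g$. For $k=1$ this holds because $\xi_1=e^tv$.
Suppose that it holds for some $k<n$. On $\Delta_{k+1}\subset\Delta_k$ we
then have $\ln(\xi_k/v_k)=O(1/|v_k|)$, that is, $\xi_k=v_k+O(1)$. By
\eqref{EqGood},
\[
\frac{\xi_{k+1}'}{\xi_{k+1}}=1+\frac{g'(\xi_k)}{g(\xi_k)}\,\xi_k'
=A_{k+1}\left(\frac{\xi_k'}{A_k\xi_k}+O(1/|v_k|)\right).
\]
This completes the induction.

So $\ln\xi_n$ maps $\Delta_n$ injectively into $D(\ln v_n,3/2)$, with
derivative at least $|A_n|/2$ in modulus. In that disk, the logarithms of
points of $E$ have area $O(|v_n|^{-1/2})$. Thus the proportion of $\Delta_n$
occupied by $P_n$ is $O(|v_n|^{-1/2})$. By Vitali's covering lemma, $P_n$ is
covered by such disks which become disjoint when their radii are divided by
$5$. Hence $P_n$ has area $O\bigl((|v|/e)^{-2^{n-2}}\bigr)$. Summing over $n$
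gives the asserted bound.

\emph{Step 3: conclusion.} Apply the Borel--Cantelli lemma again. For almost
every $t\in D(0,1)$, all but finitely many critical points $c\in S$ have the
property that $f_t(c),f_t^{\circ2}(c),\dots$ remain in $G$ as long as they
remain in $\{h>0\}$. Large points of $G$ have distance more than $1$ from all
critical points. So $f_t$ has separated critical orbits, with $h_1$
sufficiently large.

Let $X$ be the set of coefficient vectors without separated critical orbits.
It is a countable intersection of $\sigma$-compact sets, hence measurable.
For almost every $a$ we have $e^ta\notin X$ for almost every $t\in D(0,1)$.
By Fubini's theorem $e^{-t}X$ is a null set for some $t$, and so is $X$.
\end{proof}

\remark If the frequencies do not lie on a line through $0$, then
$S\ne\emptyset$. The sum $f'$ has infinitely many zeros near each of its
transition half-lines \cite{P}. So \eqref{EqCritical} shows that almost all
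these sums have unbounded critical values.

\begin{proposition}[All Coefficients]\label{PropPolygon}
Suppose that the convex hull of the frequencies is a polygon with $0$ in its
interior, and that the only frequencies on its boundary are the vertices. For
a side $s$, let $|s|$ be its length and $p_s$ the distance from $0$ to the
line through $s$. If
\[
\sum_s\frac{|s|}{p_s}<\frac{2\pi}{\ln2}=9.06\ldots,
\]
then $f$ has no unexpanded continuum, whatever its coefficients are.
\end{proposition}

For a regular $n$-gon centered at $0$ with $n\ge4$, the sum is
$2n\tan(\pi/n)\le8$. Arbitrary further frequencies in the interior are
allowed.

\begin{proof}
Here $h(z)/|z|$ is bounded below by a positive constant. A side
$s=[\lambda,\mu]$ corresponds to a half-strip of $S$ on which
$h(z)=p_s|z|+O(1)$ and
\[
f(z)=ae^{\lambda z}+be^{\mu z}+o(e^{h(z)}),\qquad
f'(z)=\lambda ae^{\lambda z}+\mu be^{\mu z}+o(e^{h(z)}).
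\]
The zeros of each of these two-term sums form an arithmetic progression
parallel to the half-strip, with step length $2\pi/|s|$. At a fixed positive
distance from its zeros, each sum is comparable to $e^h$ in the half-strip.

By Rouch\'e's theorem, the large critical points in the half-strip are simple
and lie near distinct terms of the second progression. At such a point,
$f(c)=a(1-\lambda/\mu)e^{\lambda c}+o(e^{h(c)})$, so
$\ln|f(c)|=p_s|c|+O(1)$. Hence the total number of critical points with
$|f(c)|\le X+1$ is at most
\[
\kappa\ln X+O(1),\qquad\text{where }
\kappa=\frac1{2\pi}\sum_s\frac{|s|}{p_s}<\frac1{\ln2}.
\]
There are also $\delta\in(0,1)$ and arbitrarily large $X$ such that the
annulus $X-\delta\le|z|\le X$ has distance at least $\delta$ from all the
progressions. For large such $X$, we have $|f|>X+1$ on this annulus.

Suppose that there is an unexpanded continuum. Apply Lemma~\ref{LemDegree}
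with $r=\delta/2$, and let $n$ be minimal with $|y_n|>X$. For $j\le n-2$ we
have $|y_j|<X-\delta$. Moreover, $|y_{n-1}|<X-\delta$ or $|y_n|>X+1$. So
$|y_n-y_j|>\delta$ for all $j<n$, and $B_n$ is disjoint from the other $B_j$.
Applying iterates of $f$, we see that all the $B_j$ are pairwise disjoint.

A critical point in $B_j$ with $j\le n-2$ satisfies $|f(c)|\le X+1$, and
$B_{n-1}$ contains boundedly many critical points. Therefore
$2^{\nu_n}=O(X^{\kappa\ln2})=o(X)$. This contradicts Lemma~\ref{LemDegree},
because $|y_n|>X$.
\end{proof}

\begin{theorem}[Escaping Points Lie on Rays]\label{ThmMain}
Let $f$ be an exponential sum \eqref{EqSum} and $z\in I(f)$. Suppose that one
of the following holds:
\begin{enumerate}
\item the coefficients lie outside a certain Lebesgue null set in $\C^N$,
which depends only on the frequencies;
\item the frequencies lie on a line through $0$, or they satisfy the
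hypotheses of Proposition~\ref{PropPolygon};
\item $\limsup_{n\to\infty}N^{-n}\ln|z_n|=\infty$, which is true in
particular if $z$ is fast escaping.
\end{enumerate}
Then for all large $n$, the point $z_n$ is the initial point of a ray tail
whose other points are fast escaping. Moreover, $z$ is joined to $\infty$ by
a curve on which $f^{\circ n}\to\infty$ uniformly. In cases 1 and 2, $f$ thus
satisfies the strong form of Eremenko's conjecture.
\end{theorem}

\begin{proof}
If the frequencies lie on a line through $0$, then $S=\emptyset$ and the
critical orbits are trivially separated. So in every case, $z$ lies on no
unexpanded continuum, by Lemmas~\ref{LemSlow} and~\ref{LemSeparated} and
Propositions~\ref{PropAE} and~\ref{PropPolygon}. Theorem~\ref{ThmTails} gives
the tails. For any entire function, a point which has an iterate on a ray
tail is joined to $\infty$ by a uniformly escaping curve, obtained by taking
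maximal lifts \cite[Proposition~2.3]{RRRS}.
\end{proof}

\section{Adding a Linear Term}\label{SecChannels}

\Intro{In this section and the next, $f$ is the map \eqref{EqExample}. We
first find regions which trap connected sets of escaping points.}

Put $\omega=1000$ and $z=x+iy$, and write
\[
f(z)=z+1+e^z+u(z),\qquad u(z)=e^{(1/2-i\omega)(z-i)},\qquad
\ell(z)=x-\frac y{2\omega}.
\]
Then
\[
|u(z)|=e^{x/2+\omega(y-1)},\qquad \arg u(z)=-\omega\ell(z)-\tfrac12 .
\]
So $u$ has constant argument on each of the almost vertical lines
$\ell=\text{const}$. Every argument occurs as $\ell$ runs through an interval
of length $1/10$. With $\eps=10^{-100}$,
\begin{equation}\label{EqSmall}
|u(z)|,\ |u'(z)|\le\eps e^{x/2}\qquad\text{for } y\le1/2 .
\end{equation}
For $k\ge0$, define the \emph{channel} $\Sigma_k$ and the wider strip $\Pi_k$
by
\[
\Sigma_k=\{|y+2\pi k|<\eta(x)\},\qquad \Pi_k=\{|y+2\pi k|<4\},
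\]
where $\eta(x)=\frac14-\frac18\min\{1,e^{x/2}\}$. We will often use the
following remark: if a connected set $Y$ meets an open set $\Omega$ and
$f(Y)\cap f(\partial\Omega)=\emptyset$, then $Y\subset\Omega$.

\overview As in \cite{MRW}, we enclose a component of $I(f)$ between
unbounded sets of non-escaping points, and we force all enclosed points but
one to return to a bounded set. Orbits run through the channels from left to
right. Our special orbit alternates between the right end of $\Sigma_0$ and
distant channels $\Sigma_k$. While it is in $\Sigma_k$, the image of its
component is trapped in $\Pi_k$. Pulling $\Pi_k$ back produces L-shaped
regions with one horizontal and one steep leg. A long pull-back along
$\Sigma_0$ then moves the steep leg far to the left. The points left behind
in $\Sigma_0$ must pass close to the origin. Long stays near an invariant
line were used in a related way by Devaney and Jarque \cite{DJ}.

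\begin{lemma}[Dynamics in the Channels]\label{LemChannel}
Let $k\ge0$.
\begin{enumerate}
\item For $z\in\overline{\Sigma_k}$ we have $\Re f(z)\ge x+0.9$,
$\ell(f(z))\ge\ell(z)+0.9$, and $|f(z)-z|\le1.1(1+e^x)$.
\item The upper boundary of $\Sigma_k$ is mapped strictly above
$\overline{\Sigma_k}$, and the lower boundary strictly below.
\item The map $f$ is injective on $\Sigma_k$, and
$f(\Sigma_k)\supset\Sigma_k$. All iterates of the inverse branch
$\varphi_k\colon\Sigma_k\to\Sigma_k$ are $2$-Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from \eqref{EqSmall} and $\cos(1/4)>0.96$.

On the upper boundary,
\[
\Im f(z)+2\pi k\ge\eta(x)+e^x\sin(1/8)-\eps e^{x/2},
\]
while $\eta(\Re f(z))\le\eta(x+0.9)$. For $x\ge-1$, the error
$\eps e^{x/2}$ is smaller than $e^x\sin(1/8)$. For $x<-1$, it is smaller than
$\eta(x)-\eta(x+0.9)\ge0.07e^{x/2}$. The lower boundary is treated in the
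same way.

On the convex strip $|y+2\pi k|\le1/4$ we have
$\Re f'\ge1+0.9e^x-\eps e^{x/2}>1/2$. So $f$ is injective and proper there.
By part 2, $f(\Sigma_k)\cap\Sigma_k$ is non-empty, open and closed in
$\Sigma_k$, hence equal to $\Sigma_k$. Also $|f'|\ge1$ for $x\ge0$ and
$|f'|\ge1-\eps e^{x/2}$ for $x<0$. Real parts drop by at least $0.9$ under
$\varphi_k$, so $|(\varphi_k^{\circ m})'|\le1.1$ for all $m$. Finally, any
two points of $\Sigma_k$ are joined in $\Sigma_k$ by one horizontal and one
vertical segment, of total length at most $\sqrt2$ times their distance.
\end{proof}

\begin{lemma}[Barriers]\label{LemBarrier}
Let $k\ge1$. A connected subset of $I(f)$ which meets $\{|y+2\pi k|\le2\}$ is
contained in $\Pi_k$.
\end{lemma}

\begin{proof}
Let $y_*=-2\pi k\pm\pi$. In the coordinate $\zeta=z-iy_*=\xi+iv$, the map
becomes $g(\zeta)=\zeta+1-e^\zeta+u(\zeta+iy_*)$. For $|v|\le1$, the last
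term has modulus at most $\eps e^{\xi/2}$.

The closed unit disk is forward invariant, since
$|\zeta+1-e^\zeta|\le e-2$ on it. If $\xi\le-1/2$ and $|v|\le1/2$, then $g$
increases $\xi$ by an amount in $[0.39,1.01]$, and it increases $|v|$ by at
most $\eps e^{\xi/2}$. Hence every point with $\xi\le1/2$ and $|v|\le1/4$
eventually enters the unit disk.

If $\xi\ge1/2$ and $|v|\le1/4$, then $\Re g(\zeta)\le\xi+1-0.96e^\xi<0$. It
follows that escaping points with $|v|\le1/4$ satisfy $\xi>1/2$ and
$\Im g(\zeta)\ne0$. For $\xi\ge1/2$ and $v=\pm1/4$, the numbers
$\Im g(\zeta)$ and $v$ have opposite signs, because $e^{1/2}\sin(1/4)>0.4$.

Consider the function which equals the sign of $v$ for $|v|\ge1/4$, and the
sign of $-\Im g(\zeta)$ for $|v|\le1/4$. On $I(f)$ it is well defined and
continuous, with values $\pm1$. So no connected subset of $I(f)$ meets both
$\{v\ge1/4\}$ and $\{v\le-1/4\}$. The lemma follows, as $2<\pi-1/4$ and
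$\pi+1/4<4$.
\end{proof}

For real $t$, let $A(t)=\Sigma_0\cup\{y\ge0,\ \ell(z)<t\}$. This set is open.

\begin{lemma}[Sliding to the Left]\label{LemSlide}
Let $t\le200$. If $Y$ is connected, meets $\Sigma_0$ and satisfies
$f(Y)\subset A(t)$, then $Y\subset A(t-1/2)$.
\end{lemma}

\begin{proof}
Choose $s\in[t-0.6,t-0.5]$ such that $\arg u=1$ on the line $\ell=s$. It
suffices to show that $f(\partial A(s))$ avoids $A(t)$.

By Lemma~\ref{LemChannel}, the lower boundary of $\Sigma_0$ is mapped below
$\Sigma_0$. The part of the upper boundary with $\ell\ge s$ is mapped above
$\Sigma_0$, to points with $\ell>t$.

The rest of $\partial A(s)$ is the half-line $\ell=s$, $y\ge\eta(x)$. Where
$y\le1.2$, both $e^z$ and $u$ have argument in $(0,1.2]$. Where $y\ge1.2$, we
have $|u/e^z|=e^{\omega(y-1)-x/2}>e^{99}$. In both cases $e^z+u$ has argument
in $(0,1.2]$, so its real part, its imaginary part and its value under $\ell$
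are positive. Again $f(z)$ lies above $\Sigma_0$ and $\ell(f(z))>s+1>t$.
\end{proof}

A \emph{corner} is either the point $\tau=100$, or a point
$\tau=H(2\omega+i)$ where $H$ is a positive multiple of $\pi$. With
$\zeta=\xi+iv$, we attach to it the half-strip and the L-shaped region
\begin{align*}
\Lambda(\tau)&=\tau+\{\xi\ge0,\ |v|<1/8\},\\
V(\tau)&=\tau+\bigl(\{\ell(\zeta)>-51,\ |v|<1/8\}\cup
\{|\ell(\zeta)|<51,\ v>-1/8\}\bigr).
\end{align*}
The two parts of $V(\tau)$ are its \emph{horizontal leg} and its \emph{steep
leg}. We also need the set
\[
\Phi=\{|w|\le e^{-40}\}\cup\{-1.1\le\arg w\le-0.1\}
\cup\{0.1\le\arg w\le1.3,\ |w|\ge e^{40}\}.
\]

\begin{lemma}[Trapping at a Corner]\label{LemCorner}
Let $\tau$ be a corner. On $\Lambda(\tau)$ we have
\begin{equation}\label{EqExp}
|f(z)e^{-z}-1|\le10^{-3},\qquad |f'(z)e^{-z}-1|\le10^{-3}.
\end{equation}
If $Y$ is connected, meets $\Lambda(\tau)$ and satisfies
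$e^{-\tau}f(Y)\cap\Phi=\emptyset$, then $Y\subset V(\tau)$.
\end{lemma}

\begin{proof}
Write
\[
\Psi(\zeta)=e^{-\tau}f(\tau+\zeta)=e^\zeta+U(\zeta)+e^{-\tau}(\tau+\zeta+1).
\]
Here $\arg U(\zeta)=\text{const}-\omega\ell(\zeta)$, and
\[
|U(\zeta)/e^\zeta|=e^{\omega(v-1)-\xi/2+\sigma},\qquad
\sigma=\omega\Im\tau-\tfrac12\Re\tau\in\{0,-50\}.
\]
We work in the region $\ell(\zeta)\ge-51$, $v\ge-1/8$. There
$s:=\xi+52\ge0$ and $|v|\le2\omega s$. With $t=\Re\tau\ge100$, the last term
of $\Psi$ has modulus at most
\[
e^{52-t-s}(2t+53+2001s)\,|e^\zeta|<10^{-10}|e^\zeta|.
\]
For $|v|\le1/8$ we have $|U/e^\zeta|<e^{-800}$, and \eqref{EqExp} follows.
For $|\ell(\zeta)|\le51$ and $v\ge1.2$ we have $|U/e^\zeta|>e^{100}$.

Choose $s_-\in[-51,-50]$ and $s_+\in[50,51]$ such that $\arg U=\pm1$ on the
line $\ell(\zeta)=s_\pm$. Let
\[
\Omega=\{v>-1/8,\ \ell(\zeta)>s_-\}\setminus\{v\ge1/8,\ \ell(\zeta)\ge s_+\}.
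\]
Then $\Lambda(\tau)\subset\tau+\Omega\subset V(\tau)$. It suffices to show
that $\Psi$ maps each of the four sides of $\Omega$ into $\Phi$.

On the side $v=-1/8$, the argument of $\Psi$ is within $0.01$ of $-1/8$. On
the side $v=1/8$, it is within $0.01$ of $1/8$, and $|\Psi|\ge e^{49}$.

On the side $\ell(\zeta)=s_+$, we distinguish $v\le1.2$ and $v\ge1.2$. In
both cases $e^\zeta+U$ has argument in $[1/8,1.2]$ and modulus at least
$|e^\zeta|\ge e^{50}$. So $\Psi$ lies in the third part of $\Phi$.

On the side $\ell(\zeta)=s_-$, suppose first that $|U|\ge100|e^\zeta|$. Then
$\arg\Psi$ is within $0.02$ of $-1$. Otherwise $v<1.2$, so $\xi<-49$ and
$|\Psi|\le102e^{-49}<e^{-40}$.
\end{proof}

By \eqref{EqSmall}, the estimates \eqref{EqExp} also hold on
$\Pi_k\cap\{x\ge50\}$, $k\ge1$, when $f$ is replaced by $f+2\pi ik$.

\section{A Point Component of the Escaping Set}\label{SecPoint}

\Intro{We link the distant strips $\Pi_k$ to $\Sigma_0$ by chains of corners,
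choose an orbit which follows these chains, and determine its component.}

Let $\tau_0=100$. Given $\tau_j$, let $\tau_{j+1}$ be the first corner with
$\Im\tau_{j+1}\in2\pi\Z$ and $\Re\tau_{j+1}\ge e^{\Re\tau_j}$. Put
$\tau_{j+1}'=\tau_{j+1}+\pi(2\omega+i)$. Then
\[
e^{\Re\tau_j}\le\Re\tau_{j+1}<\Re\tau_{j+1}'\le2e^{\Re\tau_j}.
\]
Note that $e^{\tau_j}>0$ and $e^{\tau_j'}<0$. For $j\ge1$, let
$k_j=\lceil e^{\Re\tau_j'}\rceil$. Then $\ln k_j\ge e^{100}$, and the $k_j$
grow like iterated exponentials.

\begin{lemma}[Chains of Corners]\label{LemChain}
For $j\ge1$, the sets $e^{-\tau_{j-1}}V(\tau_j)$,
$e^{-\tau_{j-1}}V(\tau_j')$ and $e^{-\tau_j'}\Pi_{k_j}$ are disjoint from
$\Phi$.
\end{lemma}

\begin{proof}
Let $\tau\in\{\tau_j,\tau_j'\}$ and $r=e^{\tau_{j-1}}$. The set $V(\tau)$
lies in the first quadrant and has real parts at least $r/2$. On its
horizontal leg, $\arg z<0.01$. A point of its steep leg with $\arg z\le1.3$
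satisfies $|z|\le4\ell(z)\le4(\Re\tau+51)\le9r$. This settles the first two
sets. The third lies in $\{6<\Im w<7\}$, which avoids $\Phi$.
\end{proof}

\begin{theorem}[An Elementary Counterexample]\label{ThmPoint}
For $f(z)=z+1+e^z+e^{(1/2-1000i)(z-i)}$, the set $I(f)$ has a connected
component which consists of a single point.
\end{theorem}

\begin{proof}
Write $B(a)$ for the closed disk of radius $1/10$ about $a$. If $g$ is entire
and $|g(z)e^{-z}-1|\le10^{-3}$ on $B(a)$, then
\begin{equation}\label{EqCover}
g(B(a))\supset\overline D(e^a,|e^a|/20).
\end{equation}
This follows from Rouch\'e's theorem, since $|e^\zeta-1|>0.09$ for
$|\zeta|=1/10$.

\medskip
\emph{Step 1: the orbit.} We construct compact sets $Q_n$ with
$f(Q_n)\supset Q_{n+1}$. This is done in stages $j=1,2,\dots$, where stage
$j$ occupies the times $p_j\le n<p_{j+1}$, and $p_1=0$. Given $p_j$, put
\[
M_j=\max_{|z|\le j}|f^{\circ p_j}(z)|,\qquad n_j=\lceil4M_j\rceil+400,\qquad
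q_j=p_j+n_j+j+1 .
\]
To the times $n=p_j,\dots,q_j-1$ we assign, in this order, the corners
\[
\tau(n)\colon\quad\underbrace{\tau_0,\dots,\tau_0}_{n_j+1},\
\tau_1,\dots,\tau_{j-1},\ \tau_j' .
\]
Let $x_{p_j}=200+j$ and $x_{n+1}=e^{x_n}$ for these $n$. By induction,
$x_n\ge\Re\tau(n)+100$. So
\[
Q_n:=B\bigl(x_n+i\Im\tau(n)\bigr)\subset\Lambda(\tau(n)).
\]
As $0\le\Im\tau(n)\le x_n/2000$, we get $f(Q_n)\supset Q_{n+1}$ for
$p_j\le n\le q_j-2$ from \eqref{EqExp} and \eqref{EqCover}.

Write $k=k_j$ and $X=x_{q_j}$, so that $X\ge1000k$. At the last corner the
sign changes, and
\[
f(Q_{q_j-1})\supset\overline D(-X,X/20)\supset\Sigma_k\cap\{|x+X|\le3\}.
\]
Put $b=\ln(2\pi k)$ and
\[
Q'=B(\ln b-2\pi ik)\subset\Sigma_k,\qquad Q''=B(b+i\pi/2-2\pi ik).
\]
Applying \eqref{EqCover} to $f+2\pi ik$ gives $f(Q')\supset Q''$ and
$f(Q'')\supset\overline D(0,\pi k/10)$. The latter disk contains $B(201+j)$,
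the first set of the next stage.

By Lemma~\ref{LemChannel}, the sets $\varphi_k^{\circ m}(Q')$ have diameter
at most $0.4$. The image of the center moves to the left by at least $0.9$ in
each step, and by at most $2.2$ in each step which ends in the left
half-plane. Let $m$ be minimal such that its real part is at most $-X$. Then
$\varphi_k^{\circ m}(Q')\subset f(Q_{q_j-1})$. Moreover
$0.9m\le X+\ln b+3$, so $m\le1.2X$. We finish the stage with the sets
\[
\varphi_k^{\circ m}(Q'),\ \dots,\ \varphi_k(Q'),\ Q',\ Q''
\]
at the times $q_j,\dots,q_j+m+1$, and we put $p_{j+1}=q_j+m+2$.

By compactness there is a point $z$ with $z_n\in Q_n$ for all $n$. It
escapes, because $|z_n|\ge j$ throughout stage $j$. Let $C$ be its component
in $I(f)$, and put $C_n=f^{\circ n}(C)$. Below, $k$, $X$, $m$, $b$ and $Q''$
refer to stage $j$.

\medskip
\emph{Step 2: trapping the component.} Each $C_n$ is a connected subset of
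$I(f)$ containing $z_n$. By Lemma~\ref{LemBarrier}, $C_n\subset\Pi_k$ for
$q_j\le n<p_{j+1}$. Going backwards from time $q_j$, Lemmas~\ref{LemCorner}
and~\ref{LemChain} give
\begin{equation}\label{EqTrapV}
C_n\subset V(\tau(n))\qquad(p_j+n_j\le n<q_j).
\end{equation}
Since $V(\tau_0)\subset A(151)$ and $\Lambda(\tau_0)\subset\Sigma_0$,
Lemma~\ref{LemSlide} then gives
\begin{equation}\label{EqTrapA}
C_{p_j+\nu}\subset A\bigl(151-(n_j-\nu)/2\bigr)\qquad(0\le\nu\le n_j).
\end{equation}

By \eqref{EqTrapA} for stage $j+1$, the set $C_{p_{j+1}}$ lies in
$\{y>-1/4\}$. So $|e^z+u|\ge2k$ on $C_{q_j+m+1}$, which implies
\[
C_{q_j+m+1}\subset\Pi_k\cap\{x\ge\ln k\}.
\]
The image of $\partial\Sigma_k$ avoids the set on the right: for $x\le5$ we
have $\Re f<200$, and for $x\ge5$ we have $|\Im f+2\pi k|>4$. Hence
$C_{q_j+m}\subset\Sigma_k$. Using parts 1 and 2 of Lemma~\ref{LemChannel}, we
obtain
\begin{equation}\label{EqTrapSigma}
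C_{q_j+m}\subset\Sigma_k\cap\{x\ge50\},\qquad
C_n\subset\Sigma_k\quad(q_j\le n\le q_j+m).
\end{equation}

\medskip
\emph{Step 3: points of $C$ cannot lag behind.} Fix $w\in C$ and let
$j\ge|w|$. Then $|w_{p_j}|\le M_j$, so
\[
\ell(w_{p_j})\ge-2M_j>151-n_j/2 .
\]
By \eqref{EqTrapA}, $w_{p_j}\in\Sigma_0$. In $\Sigma_0$, the function $\ell$
increases by at least $0.9$ in each step, while the threshold in
\eqref{EqTrapA} increases by $1/2$. Hence $w_n\in\Sigma_0$ for
$p_j\le n\le p_j+n_j$.

Suppose that $\Re w_{p_j}<200$. By Lemma~\ref{LemChannel} and the choice of
$n_j$, one of these points $w_n$ then lies in the bounded set
$\Sigma_0\cap\{0\le x\le200\}$. Since $w$ escapes, this happens for only
finitely many $j$. From now on, let $j$ be so large that
$\Re w_{p_j}\ge200$ in this and all later stages. We claim that
\begin{equation}\label{EqFollow}
w_n\in\Lambda(\tau(n))\quad\text{and}\quad\Re w_n\ge\Re\tau(n)+100
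\qquad(p_j\le n<q_j).
\end{equation}
For $n\le p_j+n_j$ this is clear. Suppose that it holds for some $n$ with
$p_j+n_j\le n\le q_j-2$. By \eqref{EqExp}, $|\arg w_{n+1}|<1/7$ and
\[
\ell(w_{n+1})\ge e^{\Re\tau(n)+99}\ge\Re\tau(n+1)+101 .
\]
So $\ell(w_{n+1}-\tau(n+1))\ge101$. By \eqref{EqTrapV}, $w_{n+1}$ lies on the
horizontal leg of $V(\tau(n+1))$, and \eqref{EqFollow} holds for $n+1$.

\medskip
\emph{Step 4: points of $C$ cannot run ahead.} By \eqref{EqFollow} and
\eqref{EqExp} at time $q_j-1$, we have $\Re w_{q_j}<0$. By
\eqref{EqTrapSigma}, the orbit reaches the right half-plane within $m$ steps
inside $\Sigma_k$. Steps from the left half-plane have length at most $2.2$.
Therefore
\[
|w_{q_j}|\le2.2m+2\pi k+1\le3X=3x_{q_j}.
\]
For $p_j\le n<q_j$, the inequality $|w_{n+1}|\le3x_{n+1}=3e^{x_n}$ implies
$\Re w_n\le x_n+2$ by \eqref{EqExp}, and hence $|w_n|\le3x_n$. So for all
large $j$,
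\begin{equation}\label{EqBound}
|w_{p_j}|\le3(200+j).
\end{equation}

\medskip
\emph{Step 5: expansion.} The point $w'=w_{q_j+m+1}$ lies in
$\Pi_k\cap\{x\ge50\}$, and $|f(w')|\le3(201+j)$ by \eqref{EqBound}. So
$e^{w'}/(2\pi ik)$ is within $0.01$ of $1$. The only logarithm of $2\pi ik$
within distance $0.1$ of $\Pi_k$ is the center of $Q''$. Thus $w'\in Q''$.

At each time $n$ of stage $j$, other than $q_j\le n<q_j+m$, the points $w_n$
and $z_n$ therefore lie together in one of the convex sets
\[
\Lambda(\tau(n)),\qquad\Sigma_k\cap\{x\ge50\},\qquad Q''.
\]
On each of these, $|f'|\ge e^{49}$ and $\arg f'$ is within $1/7$ of a
constant. So every such step multiplies $|w_n-z_n|$ by at least $4$. By
\eqref{EqTrapSigma} and part 3 of Lemma~\ref{LemChannel}, the other $m$ steps
together divide it by at most $2$. Hence for all large $j$,
\[
|w_{p_{j+1}}-z_{p_{j+1}}|\ge2\,|w_{p_j}-z_{p_j}|.
\]
By \eqref{EqBound}, these distances are $O(j)$. So they vanish for large $j$.

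We have shown that $C$ is contained in the countable set
$\bigcup_n(f^{\circ n})^{-1}(z_n)$. Since $C$ is connected, $C=\{z\}$.
\end{proof}

\section{Epilogue: The Exceptional Coefficients}\label{SecEpilogue}

Theorem~\ref{ThmPoint} shows that the curves found in \cite{RS} need not
exist for exponential polynomials, even if the only non-constant coefficient
is linear. For constant coefficients, Theorem~\ref{ThmMain} leaves a null set
of sums undecided. By Theorem~\ref{ThmTails}, the strong form of Eremenko's
conjecture would follow for all of them from a negative answer to this
question: \emph{can an exponential sum have an unexpanded continuum?}

We expect that it cannot, but we have no proof. By Lemma~\ref{LemDegree},
such a continuum requires infinitely many critical orbits to pass very close
to other critical points. Excluding this for an individual sum appears to be
a Diophantine problem. We have also not tried to extend to our rays the
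labeling by external addresses or the dimension results of \cite{RS}.

\end{document}
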